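\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{\bfseries Theorem}[section]
\newtheorem{prop}[thm]{\bfseries Proposition}
\newtheorem{cor}[thm]{\bfseries Corollary}
\newtheorem{df}[thm]{\bfseries Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{\bfseries Example}
\newtheorem{nota}[thm]{\bfseries Notation}
\newtheorem{obs}[thm]{\bfseries Observation}
\newtheorem{rem}[thm]{\bfseries Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\st}{\text{\pounds}}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{On the non-vanishing of the finite logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

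\begin{abstract}
We prove that Kontsevich's finite logarithm is non-zero at $1/2$ for a positive proportion of all primes. Equivalently, a positive proportion of primes satisfy $2^{p-1}\not\equiv1 \pmod{p^2}$. In particular there are infinitely many non-Wieferich primes. We prove the same for the base $3$ and for the Fibonacci quotient, so that infinitely many primes are not Wall--Sun--Sun primes. We also show that almost every integer is a base with infinitely many non-Wieferich primes. All results are unconditional.
\end{abstract}
\maketitle
\tableofcontents

\part*{Introduction and Motivation}

In his note on the ``$1\frac12$-logarithm'' \cite{kontse}, Kontsevich studied, for an odd prime $p$, the polynomial
$$\st_1(T)=\sum_{k=1}^{p-1}\frac{T^k}{k}\ \in\F_p[T].$$
He found that it obeys the functional equations of Shannon's entropy. He concluded that a random variable with rational probabilities has an entropy modulo $p$ for all but finitely many $p$. Elbaz-Vincent and Gangl \cite{evg} call $\st_1$ the \emph{finite $1$-logarithm}. They related it to Cathelineau's infinitesimal polylogarithms \cite{cathe} and, with the help of a theorem of Besser \cite{besser}, obtained functional equations for its analogues of higher weight. They also recalled that these polynomials go back to Mirimanoff, and they expressed a guarded hope of learning more from them about the obstructions to Fermat's equation.

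These works tell us which combinations of values vanish. They leave open whether the values themselves are non-zero, and this question is an old one. The entropy of a fair coin is
$$\st_1(\tfrac12)\equiv\frac{2^{p-1}-1}{p}\pmod p,$$
and the primes for which it vanishes are the \emph{Wieferich primes}. Wieferich \cite{wief} proved that the first case of Fermat's last theorem can fail only for such an exponent. The only known examples are $1093$ and $3511$. Nevertheless, as far as we know, it had not been proved that infinitely many primes are \emph{not} Wieferich primes. The same applies to the base $3$, which occurs in Mirimanoff's criterion \cite{rib}, and to the Fibonacci quotient, which occurs in the work of Wall \cite{wall} and of Sun and Sun \cite{sunsun}.

Silverman \cite{silv} deduced from the $abc$ conjecture that there are $\gg\log x$ non-Wieferich primes up to $x$. The unconditional results known to us let the base grow with $p$. Lenstra \cite{lenstra} showed that $a^{p-1}\not\equiv1\pmod{p^2}$ for some $a\leqslant4(\log p)^2$. Bourgain, Ford, Konyagin and Shparlinski \cite{bfks} lowered the exponent, in particular to $5/3+o(1)$ for almost all $p$.

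Our main result (Theorem \ref{main}) is the following: \emph{the primes with $2^{p-1}\not\equiv1\pmod{p^2}$ have lower density greater than $0.07$, and the corresponding sets for the base $3$ and for the Fibonacci quotient also have positive lower density.} We show moreover that the bound for the least good base can be replaced, for almost all $p$, by any function tending to infinity (Theorem \ref{least}). Finally, almost every integer is a good base for infinitely many $p$ (Theorem \ref{almostall}).

The proof uses the analogy between $\st_1$ and the infinitesimal dilogarithm as a congruence between Taylor series. Below order $p$, the expansion of $\st_1$ at a rational point is the reduction of a series which does not depend on $p$, except for its constant term. For $\st_1(X)$ and $\st_1(-X)$ at the four points $0,\infty,1,-1$, the only constant which occurs is the Fermat quotient of $2$. We replace this constant by $0$, multiply by polynomials of degree about $n$, and keep $n$ coefficients at each point. This gives a matrix over $\Q$ of size about $4n$, which is then examined in two ways:
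$$\begin{array}{ccc}
\fbox{logarithms over $\Q$}&\xrightarrow{\ \text{reduction at a Wieferich prime}\ }&\fbox{polynomials over $\F_p$}\\[4pt]
\big\downarrow&&\big\downarrow\\[4pt]
\fbox{a determinant $\Delta_n\neq0$}&&\fbox{a high power of $p$ divides $\Delta_n$}
\end{array}$$
The size of $\Delta_n$ leaves room for a divisor of about $\exp(2.24\,n^2)$. If almost all primes were Wieferich primes, they would supply one of about $\exp(2.66\,n^2)$.

Several of the tools are classical. The idea of playing Pad\'e approximation against reduction modulo many primes is due to D.~and G.~Chudnovsky \cite{chud}. It was developed by Andr\'e \cite{andre} and Bost \cite{bost}, and our accounting of sizes and denominators is close in spirit to that of Calegari, Dimitrov and Tang \cite{cdt}. The use of interpolation determinants follows Laurent \cite{laurent}. Our zero estimate is a simple case of Shidlovsky's lemma at several points (cf.~\cite{bb}). The differential equation of $\st_1$ was exploited, for a single prime, by Heath-Brown \cite{hb}. What we add is the remark that Fermat quotients are constants of integration for this equation, together with configurations of points for which the resulting inequality is strong enough.

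\medskip
The paper has three parts. Part I recalls the finite logarithm and attaches entropy functions to a configuration of points. Part II states the results and reduces them to four statements about one determinant. These four statements are proved in Part III.

\part{Preliminary Background}

\section{Definitions of Fermat quotients and their link with the finite logarithm}

\subsection{The rational case}
Let $p$ be an odd prime. The \emph{Fermat quotient} of a $p$-adic unit $x$ is
$$q_p(x)=\frac{x^{p-1}-1}{p}\ \bmod p .$$
It satisfies $q_p(xy)=q_p(x)+q_p(y)$. Since $\frac1p\binom pk\equiv(-1)^{k-1}/k \pmod p$ for $0<k<p$, we have
\begin{equation}\label{binom}
\frac{(1+T)^p-1}{p}\equiv\log(1+T)\pmod{(p,T^p)} .
\end{equation}
Here and below, a congruence modulo $(p,T^p)$ means that the coefficients of degree less than $p$ are $p$-integral and congruent modulo $p$.

\begin{obs}
The same computation gives $\st_1(T)\equiv\big(1-T^p-(1-T)^p\big)/p$. If $x$ and $1-x$ are units, it follows that
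$$\st_1(x)=-x\,q_p(x)-(1-x)\,q_p(1-x).$$
This is Shannon's formula with $q_p$ in place of the logarithm. In particular $\st_1(\frac12)=q_p(2)$ and $\st_1(-1)=-2q_p(2)$.
\end{obs}

\subsection{Number fields}
Let $K$ be a number field and $\pp$ an unramified prime above $p$. Let $\sigma$ be the Frobenius automorphism of the completed local ring $\OO_\pp$. For a unit $x$ of $\OO_\pp$ we define $q_\pp(x)$ in the residue field by
\begin{equation}\label{qp}
x^p\equiv\sigma(x)\big(1+p\,q_\pp(x)\big)\pmod{p^2}.
\end{equation}
This homomorphism extends $q_p$ and vanishes on roots of unity.

\begin{ex}\label{fibo}
Let $\phi=(1+\sqrt5)/2$, and let $F_n=(\phi^n-(-\phi)^{-n})/\sqrt5$ be the Fibonacci numbers. If $p\equiv\pm1\pmod5$, then
$$F_{p-1}/p\equiv2q_\pp(\phi)/\sqrt5\pmod\pp$$
for both primes $\pp$ of $\Q(\sqrt5)$ above $p$. Such a $p$ is a \emph{Wall--Sun--Sun prime} when $p^2$ divides $F_{p-1}$.
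\end{ex}

\begin{nota}
Densities of sets of primes are natural densities relative to the set of all primes. We write $z_+=\max(z,0)$. We use freely the prime number theorem in arithmetic progressions.
\end{nota}

\section{Configurations and their entropy functions}\label{config}

\begin{df}
A {\rm configuration} over $K$ consists of the following data.
\begin{enumerate}
\item Two finite sets $S,B\subset\OO_K^2$, which may overlap, with $3\leqslant d=|S|\leqslant m=|B|$. Any two distinct elements of $S\cup B$ are linearly independent.
\item For each $a\in B$, a vector $a^*\in\OO_K^2$ with $\det(a,a^*)=1$.
\item For each $a\in B$ and $b\in S$ with $a\neq b$, a constant $r_{ab}\in K$.
\end{enumerate}
\end{df}

The points of $S$ will be the singularities of our functions, and those of $B$ the points where we expand them. We write $x,y$ for the coordinates on $K^2$, and we put $\ell_b(w)=\det(b,w)$. For $a\neq b$ let
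$$\lambda_{ab}(u)=r_{ab}+\log\frac{\ell_b(a+ua^*)}{\ell_b(a)}
=r_{ab}+\log\Big(1+\frac{\ell_b(a^*)}{\ell_b(a)}\,u\Big)\ \in K[[u]].$$
The vectors $c\in K^S$ with $\sum_bc_b\ell_b=0$ form a space of dimension $d-2$. We fix a basis $c^{(3)},\dots,c^{(d)}$ of this space with coordinates in $\OO_K$.

\begin{df}
For $a\in B$ put $E_{1,a}=x(a)$ and $E_{2,a}=y(a)$. For $3\leqslant j\leqslant d$, the {\rm entropy functions} of the configuration are
$$E_{j,a}(u)=\sum_{b\in S,\ b\neq a}c^{(j)}_b\,\ell_b(a)\,\lambda_{ab}(u).$$
\end{df}

Let $\Sigma$ be the finite set of rational primes which are even, or ramify in $K$, or divide the norm of some non-zero $\ell_b(a)$, or divide the denominator of some $r_{ab}$.

\begin{df}
A prime $p\notin\Sigma$ is {\rm exceptional} for the configuration if
$$q_\pp(\ell_b(a))\equiv r_{ab}\pmod\pp$$
for all $\pp\mid p$ and all $a\in B$, $b\in S$ with $a\neq b$.
\end{df}

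\part{The Results}

\section{Non-vanishing theorems}

\begin{thm}\label{main}
Let $r$ be a rational number, for instance $r=0$.
\begin{enumerate}
\item The primes $p$ with $q_p(2)\not\equiv r\pmod p$ have lower density greater than $0.07$.
\item The primes $p$ with $q_p(3)\not\equiv r\pmod p$ have lower density greater than $0.009$.
\item The primes $p\equiv\pm1\pmod 5$ with $F_{p-1}/p\not\equiv r\pmod p$ have lower density greater than $0.008$.
\end{enumerate}
\end{thm}

\begin{cor}
There are infinitely many primes with $2^{p-1}\not\equiv1\pmod{p^2}$, infinitely many with $3^{p-1}\not\equiv1\pmod{p^2}$, and infinitely many which are not Wall--Sun--Sun primes. The entropy $\big(\st_1(\frac12)\big)_p$ of a fair coin is a non-zero element of the $\Q$-algebra $\prod_p\F_p/\bigoplus_p\F_p$, and it does not lie in $\Q$.
\end{cor}

\begin{thm}\label{least}
For $H\geqslant4$, the primes $p$ such that $q_p(a)=0$ for all integers $1\leqslant a\leqslant H$ have upper density $O\big(H^{-1/2}\log H\big)$, with an absolute implied constant.

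Consequently, let $\psi$ be any function tending to infinity. Then for almost all $p$ there is a positive integer $a\leqslant\psi(p)$, prime to $p$, with $a^{p-1}\not\equiv1\pmod{p^2}$.
\end{thm}

\begin{thm}\label{almostall}
For all positive integers $a$ outside a set of natural density zero, the primes $p$ with $a^{p-1}\not\equiv1\pmod{p^2}$ have positive upper density.
\end{thm}

\begin{rem}
\begin{enumerate}
\item By Theorem \ref{main}, Wieferich's criterion settles the first case of Fermat's last theorem for more than $7\%$ of prime exponents. The full theorem is of course due to Wiles \cite{wiles}. Before him, Adleman and Heath-Brown \cite{ahb} and Fouvry \cite{fouvry} had obtained the first case for infinitely many exponents by another route.
\item One expects density $1$ in parts (1) and (2) of Theorem \ref{main}, and we do not prove this. Nor do we treat an arbitrary prescribed base, such as $5$. The method needs at least four points of the projective line whose cross-ratios involve only the given base.
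\end{enumerate}
\end{rem}

\section{From entropy functions to determinants}\label{dets}

We fix a configuration and let $n$ tend to infinity. Implied constants may depend on the configuration unless they are called absolute. The four statements of this section which are given without proof are proved in \S\ref{proofs}.

\subsection{The determinant}
Put
$$J=\lfloor mn/d\rfloor-(m+d)d .$$
Let $\mathcal F$ be the space of forms of degree $J-1$ in $x,y$ over $K$. It has dimension $J$. Define
$$\Phi_n:\mathcal F^d\longrightarrow\big(K[u]/u^n\big)^B,\qquad
(P_1,\dots,P_d)\longmapsto\Big(\sum_{j=1}^dP_j(a+ua^*)\,E_{j,a}(u)\Big)_{a\in B}.$$

\begin{prop}[Zero estimate]\label{zero}
The map $\Phi_n$ is injective.
\end{prop}

We write $\Phi_n$ as a matrix in the monomial bases. Its $mn$ rows are indexed by the pairs $(a,i)$ with $a\in B$ and $0\leqslant i<n$. It has $dJ=mn-O(1)$ columns. By Proposition \ref{zero}, we can append $O(1)$ standard basis vectors to obtain an invertible square matrix $M_n$. We put
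$$\Delta_n=\det M_n\in K^\times .$$

\subsection{Reduction modulo $p$}
Let $p\notin\Sigma$. We call the rows with $i<p$ the \emph{low} rows. There are $m\min(n,p)$ of them, and their entries are integral at every $\pp\mid p$.

\begin{df}
Let $\rho_n(p)$ be the largest rank, modulo a prime $\pp\mid p$, of the matrix formed by the low rows of $\Phi_n$. The {\rm defect} at $p$ is
$$e_n(p)=m\min(n,p)-\rho_n(p)\geqslant0 .$$
\end{df}

In the next statement, $\ell_b^\sigma$ is obtained by applying $\sigma$ to the coefficients of $\ell_b$.

\begin{prop}[Entropy functions become polynomials]\label{poly}
Let $p$ be exceptional and $\pp\mid p$. Let $c\in\OO_\pp^S$ satisfy $\sum_bc_b\ell_b^\sigma=0$. Then $\Lambda=\frac1p\sum_bc_b\ell_b^{\,p}$ is a form of degree $p$ with coefficients in $\OO_\pp$, and for every $a\in B$,
$$\Lambda(a+ua^*)\equiv\sum_{b\neq a}c_b\,\sigma(\ell_b(a))\,\lambda_{ab}(u)\pmod{(\pp,u^p)} .$$
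\end{prop}

For $S=\{(1,0),(0,1),(1,1)\}$, the form $\Lambda$ is a multiple of the homogenized finite logarithm.

\begin{cor}\label{split}
If $p$ is exceptional and splits completely in $K$, then $\rho_n(p)\leqslant p+J$.
\end{cor}

\begin{proof}
Here $\sigma$ is the identity. Modulo $(\pp,u^p)$, each family $(E_{j,a})_{a\in B}$ is the expansion of a single form of degree $p$. For $j=1,2$ the form is $x^p$ or $y^p$, and for $j\geqslant3$ it is given by Proposition \ref{poly}. So on the low rows, every column of $\Phi_n$ is the expansion of a form of degree $p+J-1$ over $\F_p$. These forms make up a space of dimension $p+J$.
\end{proof}

\subsection{Two inequalities}
The first inequality concerns small configurations, where the constants matter.

\begin{thm}\label{ineq}
Let $S=B$, so that $d=m$. Assume the following.
\begin{enumerate}
\item There is $\theta\in(0,\pi/4]$ such that, for each embedding $K\to\C$, the lines spanned by the elements of $B$ make pairwise angles at least $\theta$ for some Hermitian metric on $\C^2$.
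\item There are a prime ideal $\qq$ and a subset $B_0\subset B$ of size $k\geqslant0$ with the following property. For distinct $a,b\in B$, the number $\det(a,b)$ generates $\qq$ if $a,b\in B_0$, and is a unit otherwise.
\end{enumerate}
Then
$$\sum_{p\notin\Sigma,\ p\leqslant mn}e_n(p)\log p\leqslant\big(\kappa+o(1)\big)n^2,$$
where
$$\kappa=\frac{m^2-4}{2m}+\Big(\frac m2\log\frac2{\sin2\theta}-\frac m4\Big)+\frac{k(m-k)}{2m}\cdot\frac{\log N\qq}{[K:\Q]} .$$
\end{thm}

The three terms of $\kappa$ come from the denominators of the logarithm, from the infinite places, and from $\qq$. The second inequality concerns large configurations, where crude estimates are enough.

\begin{prop}\label{large}
Let $K=\Q$ and $H\geqslant2$. Suppose that all elements of $S\cup B$ have the form $(t,1)$ with $0\leqslant t\leqslant H$, and that all $r_{ab}$ vanish. Then the exceptional primes have upper density at most
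$$C\Big(\frac1d+\frac dm\Big)\log H,$$
where $C$ is an absolute constant.
\end{prop}

\section{The bases 2 and 3, and the Fibonacci quotient}

In this section we deduce Theorem \ref{main}. We always take $S=B$, so that $J\leqslant n$. Put
$$g(z)=\big(m\min(z,1)-z-1\big)_+ .$$
This function vanishes for $z\geqslant m-1$, its maximum is $m-2$, and
$$\int_0^\infty g(z)\,dz=\frac{m(m-2)^2}{2(m-1)} .$$
By Corollary \ref{split}, a completely split exceptional prime has $e_n(p)\geqslant n\,g(p/n)$.

In each of the three cases we attach to every prime $p$ a function $g_p$ with $0\leqslant g_p\leqslant g$, such that $e_n(p)\geqslant n\,g_p(p/n)$ when $p$ is exceptional. We then compute
$$G=\lim_{n\to\infty}\frac1n\sum_pg_p(p/n)\log p .$$
Let $\mathcal N$ be the set of non-exceptional primes for which $g_p$ is not the zero function. By Theorem \ref{ineq}, the exceptional primes contribute at most $\kappa+o(1)$ to this average. Hence
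$$(m-2)\sum_{p\in\mathcal N,\ p\leqslant(m-1)n}\log p\geqslant\big(G-\kappa-o(1)\big)n .$$
This holds for all large $n$, and therefore
\begin{equation}\label{dens}
\text{the lower density of $\mathcal N$ is at least }\ \frac{G-\kappa}{(m-1)(m-2)} .
\end{equation}

\subsection{The base 2}
Take $K=\Q$ and
$$B=\{(1,0),\ (0,1),\ (1,1),\ (-1,1)\}.$$
All determinants are $\pm1$, except for that of the last two vectors, which is $\pm2$. Put $r_{ab}=r$ when $a,b$ are these two vectors, and $r_{ab}=0$ otherwise. A prime outside $\Sigma$ is then exceptional exactly when $q_p(2)\equiv r$.

Theorem \ref{ineq} applies with $m=4$, $\theta=\pi/4$, $k=2$ and $\qq=(2)$. We take $g_p=g$ for all $p$. Then
$$\kappa=\tfrac32+(2\log2-1)+\tfrac12\log2=2.2328\ldots,\qquad G=\tfrac83=2.6666\ldots$$
The bound \eqref{dens} is greater than $0.072$. This proves part (1).\qed

\begin{ex}
The mechanism can be checked by hand. Take $n=J=2$ in the definition of $\Phi_n$, and use the two relations among the $\ell_b$ which express $y+x$ and $y-x$ through $x$ and $y$. The resulting $8\times8$ determinant is $r(r-1)^2(r+2)$, up to sign and a power of $2$. For $p=5$ and $r\equiv q_5(2)$ the rank is at most $7$, so $q_5(2)$ must be a root modulo $5$. Indeed $q_5(2)=3\equiv-2$.
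\end{ex}

\subsection{The Fibonacci quotient}
Take $K=\Q(\sqrt5)$ and
$$B=\{\gamma^j(1,0):0\leqslant j\leqslant4\}=\{(1,0),\ (0,1),\ (-1,\phi),\ (-\phi,\phi),\ (-\phi,1)\},$$
where $\gamma=\left(\begin{smallmatrix}0&-1\\1&\phi\end{smallmatrix}\right)$. We may take $a^*=\gamma a$. All determinants are $\pm1$ or $\pm\phi$, so $k=0$. Put $r_{ab}=r\sqrt5/2$ when the determinant is $\pm\phi$, and $r_{ab}=0$ otherwise. By Example \ref{fibo}, a prime $p\equiv\pm1\pmod5$ outside $\Sigma$ is exceptional exactly when $F_{p-1}/p\equiv r$.

In the two embeddings of $K$, the matrix $\gamma$ is conjugate to the rotation by $\pi/5$ and by $3\pi/5$ respectively. In both cases the five lines are equally spaced for a suitable metric, so $\theta=\pi/5$. We take $g_p=g$ for $p\equiv\pm1\pmod5$, and $g_p=0$ otherwise. With $m=5$ we obtain
$$\kappa=\frac{21}{10}+\frac52\log\frac2{\sin(2\pi/5)}-\frac54=2.7083\ldots,\qquad G=\frac12\cdot\frac{45}8=2.8125 .$$
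The bound \eqref{dens} is greater than $0.0086$. This proves part (3).\qed

\subsection{The base 3}
Take $K=\Q(\omega)$, with $\omega$ a primitive cube root of unity, and
$$B=\{(1,0),\ (0,1)\}\cup B_0,\qquad B_0=\{(1,1),\ (\omega,1),\ (\omega^2,1)\}.$$
The determinant of two elements of $B_0$ is a root of unity times $1-\omega$, so its Fermat quotient is $\frac12q_p(3)$. All other determinants are roots of unity. Put $r_{ab}=r/2$ for $a,b\in B_0$, and $r_{ab}=0$ otherwise. A prime outside $\Sigma$ is then exceptional exactly when $q_p(3)\equiv r$.

For the standard metric the angles are $\pi/4$, $\pi/3$ and $\pi/2$. So Theorem \ref{ineq} applies with $m=5$, $\theta=\pi/4$, $k=3$ and $\qq=(1-\omega)$, and
$$\kappa=\tfrac{21}{10}+\big(\tfrac52\log2-\tfrac54\big)+\tfrac3{10}\log3=2.91245\ldots$$
The split primes alone would give $G=2.8125$, which is too small. We therefore use the inert primes as well.

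Write $b=(b_1,b_2)$, and denote complex conjugation by a bar. We choose the basis of \S\ref{config} so that $c=c^{(3)}$ and $c=c^{(4)}$ satisfy the additional linear condition
\begin{equation}\label{extra}
\sum_bc_b\,\bar b_1\bar b_2=0 .
\end{equation}
Let $p\equiv2\pmod3$ be exceptional, so that $\sigma$ is conjugation. Every coordinate $z$ of an element of $B$ satisfies $z=\bar z^2$. Hence for $a=(a_1,a_2)\in B$,
$$\ell_b(a)=\bar b_1^2\bar a_2^2-\bar b_2^2\bar a_1^2=\sigma(\ell_b(a))\,(\bar b_2\bar a_1+\bar b_1\bar a_2).$$
For $j=3,4$ and $c=c^{(j)}$ this gives
$$E_{j,a}=\bar a_1\sum_{b\neq a}(c_b\bar b_2)\,\sigma(\ell_b(a))\,\lambda_{ab}
+\bar a_2\sum_{b\neq a}(c_b\bar b_1)\,\sigma(\ell_b(a))\,\lambda_{ab}.$$
From $\sum_bc_bb=0$ and \eqref{extra} we get
$$\sum_bc_b\bar b_2\,\ell_b^\sigma=\sum_bc_b(\bar b_1\bar b_2\,y-b_2\,x)=0,\qquad
\sum_bc_b\bar b_1\,\ell_b^\sigma=\sum_bc_b(b_1\,y-\bar b_1\bar b_2\,x)=0 .$$
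So Proposition \ref{poly} applies to both sums in the formula for $E_{j,a}$.

Modulo $(\pp,u^p)$, the constants $\bar a_1,\bar a_2$ are the expansions of $x^p,y^p$. Thus $E_3$ and $E_4$ are expansions of forms of degree $2p$. So are $E_1$ and $E_2$, which come from $x^{2p}$ and $y^{2p}$. The remaining function $E_5$ accounts for $J$ columns. Therefore
$$\rho_n(p)\leqslant(2p+J)+J .$$

We may now take $g_p=g$ for $p\equiv1\pmod3$, and
$$g_p(z)=\big(5\min(z,1)-2z-2\big)_+\qquad\text{for }p\equiv2\pmod3 .$$
The last function has integral $\frac16+\frac14=\frac5{12}$, so
$$G=\tfrac12\big(\tfrac{45}8+\tfrac5{12}\big)=3.02083\ldots$$
The bound \eqref{dens} is greater than $0.009$. This proves part (2).\qed

\section{Varying the base}

\begin{proof}[Proof of Theorem \ref{least}]
We may assume that $H$ is an integer. Apply Proposition \ref{large} with
$$B=\{(t,1):0\leqslant t\leqslant H\},\qquad S=\{(t,1):0\leqslant t\leqslant\sqrt H\}.$$
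A large prime with $q_p(a)=0$ for all $a\leqslant H$ is exceptional, which gives the first assertion. The second follows on letting $H$ tend to infinity.
\end{proof}

For Theorem \ref{almostall} we need a theorem of Hal\'asz \cite{halasz}: if $f$ is a real additive function and $\sum_{f(l)\neq0}1/l=\infty$, where $l$ runs over primes, then the integers $a$ with $f(a)=0$ have density zero.

\begin{proof}[Proof of Theorem \ref{almostall}]
Let $W$ be the set of positive integers $a$ such that $q_p(a)=0$ for a set of primes of density one. We must show that $W$ has density zero.

Consider $\prod_p\F_p$ modulo the sequences supported on a set of density zero. This is a $\Q$-vector space, and $W$ is the zero set of the completely additive function $f(a)=(q_p(a))_p$ with values in it. The values of $f$ span a space of at most countable dimension, which we embed $\Q$-linearly in $\R$. By Hal\'asz's theorem it suffices to prove that $\sum_{l\notin W}1/l$ diverges. Suppose that it converges.

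Let $C$ be the constant of Proposition \ref{large}, and fix $0<\varepsilon<\min(\frac1{20},\frac1{6C})$. Choose $z$ such that $\sum_{l>z,\ l\notin W}1/l<\varepsilon$, and let $M$ be the product of the primes up to $z$. Let $d$ be large and put $T=\lceil e^{6\varepsilon d}\rceil$.

If $1+Mh\notin W$, then $1+Mh$ has a prime factor $l>z$ outside $W$. The number of such $h\in[1,2T]$ is therefore at most
$$2\varepsilon T+\pi(2MT+1)\leqslant3\varepsilon T .$$
So for each integer $h\in(T,2T]$, at least $(1-3\varepsilon)T$ integers $j\in[1,T]$ satisfy $1+M(h-j)\in W$. We average over all $d$-element subsets of $[1,T]$, noting that $d\leqslant\varepsilon T$. We find one subset $I$ for which at least
$$(1-4\varepsilon)^d\,T\geqslant e^{\varepsilon d}\geqslant d^3$$
values of $h$ satisfy $1+M(h-j)\in W$ for all $j\in I$.

Let $S=\{(Mj,1):j\in I\}$, and let $B$ consist of $m=d^3$ of the vectors $(1+Mh,1)$ just found. All the numbers $|\ell_b(a)|$ lie in $W$, so the exceptional primes have density one. Proposition \ref{large} with $H=2MT+1$ gives
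$$1\leqslant C\Big(\frac1d+\frac1{d^2}\Big)\big(6\varepsilon d+\log(5M)\big).$$
As $d\to\infty$, the right-hand side tends to $6C\varepsilon<1$. This is a contradiction.
\end{proof}

\part{The Main Proofs}

\section{Proofs of the statements on determinants}\label{proofs}

\subsection{The congruence}

\begin{proof}[Proof of Proposition \ref{poly}]
We have $\ell_b(x,y)^p\equiv\ell_b^\sigma(x^p,y^p)\pmod p$. Hence $\sum_bc_b\ell_b^{\,p}$ is divisible by $p$, and $\Lambda$ is integral.

Now substitute $a+ua^*$. The term $b=a$, if it occurs, is $c_au^p/p$. It does not affect the coefficients of degree less than $p$. For $b\neq a$, the number $\ell_b(a)$ is a unit at $\pp$, and \eqref{binom} and \eqref{qp} give
$$\ell_b(a+ua^*)^p\equiv\sigma(\ell_b(a))\Big(1+p\,q_\pp(\ell_b(a))+p\log\frac{\ell_b(a+ua^*)}{\ell_b(a)}\Big)\pmod{(p^2,u^p)} .$$
Multiply by $c_b$ and sum over $b$. The leading terms cancel, because
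$$\sum_bc_b\,\sigma(\ell_b(a))=\sum_bc_b\,\ell_b^\sigma(\sigma a)=0 .$$
It remains to divide by $p$ and to use $q_\pp(\ell_b(a))\equiv r_{ab}$.
\end{proof}

\subsection{The zero estimate}

\begin{proof}[Proof of Proposition \ref{zero}]
Embed $K$ in $\C$. Choose coordinates $x',y'$ on $\C^2$ such that $y'$ does not vanish on $S\cup B$. Put $t=x'/y'$ and $t_a=t(a)$. Then $\ell_b=\gamma_b\,y'\,(t-t_b)$ with $\gamma_b\neq0$. The numbers $c_{jb}=\gamma_bc_b^{(j)}$ satisfy
$$\sum_bc_{jb}=\sum_bc_{jb}t_b=0 .$$
So the rational functions $R_j(t)=\sum_bc_{jb}/(t-t_b)$ are $O(t^{-3})$ at infinity.

\smallskip\noindent
\emph{First step: the differential equation.}
Near $t_a$ we use $t=t(a+ua^*)$ as local coordinate in place of $u$. Since $\sum_bc_b^{(j)}\ell_b(a)=0$, the terms in $\log y'$ cancel. Hence for $j\geqslant3$ we have $E_{j,a}=y'(a)\,h_{j,a}$, where
$$h_{j,a}(t)=\sum_{b\neq a}c_{jb}(t_a-t_b)\Big(r_{ab}+\log\frac{t-t_b}{t_a-t_b}\Big),\qquad
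h_{j,a}'(t)=(t_a-t)\,R_j(t).$$
Suppose that $\Phi_n$ has a non-zero kernel. After dehomogenizing, we obtain polynomials $A_1,\dots,A_d$ in $t$, of degree less than $J$ and not all zero, such that for each $a\in B$ the function
$$f_a=A_1+t_aA_2+\sum_{j\geqslant3}A_jh_{j,a}$$
vanishes to order at least $n$ at $t_a$.

\smallskip\noindent
\emph{Second step: no $f_a$ is identically zero.}
Suppose that $f_a=0$. Analytic continuation around $t_b$ shows that $Q_b=\sum_{j\geqslant3}c_{jb}A_j$ vanishes for every $b\in S$ other than $a$. Since $\sum_bQ_b=0$, all the $Q_b$ vanish. The vectors $c^{(j)}$ are independent, so $A_j=0$ for $j\geqslant3$. Then $A_1=-t_aA_2$ with $A_2\neq0$, and $f_{a'}=(t_{a'}-t_a)A_2$ for $a'\in B$. Thus $A_2$ has at least $(m-1)n$ zeros. This is impossible, because $J\leqslant mn/3$.

\smallskip\noindent
\emph{Third step: the Wronskian.}
Fix a base point different from all $t_b$, $b\in S$. Let $\mathcal V$ be the space of germs at this point of the form
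$$\alpha A_1+\beta A_2+\sum_{j\geqslant3}A_jh_j,\qquad\text{where }\alpha,\beta\in\C\text{ and }h_j'=(\beta-\alpha t)R_j .$$
Its dimension $\nu$ is at most $d$. By the first step, it contains an analytic continuation of each $f_a$.

Continuation along a loop fixes $\alpha,\beta$ and adds to each $h_j$ a constant which depends linearly on $(\alpha,\beta)$. So the monodromy acts unipotently on $\mathcal V$. The Wronskian $\mathcal W$ of a basis of $\mathcal V$ is therefore single-valued, and it is not identically zero. Up to a constant factor it does not depend on the basis.

Near a finite point $t_0$, the $s$-th derivative of an element of $\mathcal V$ is
$$O\big(|t-t_0|^{-s}\,\big|\log|t-t_0|\big|\big)$$
in any sector. Hence $\mathcal W$ is meromorphic at $t_0$, of order at least $-d^2$, and it has no poles outside the points $t_b$. At $t_a$ we can take a basis containing $f_a$, by the second step. The order of $\mathcal W$ at $t_a$ is then at least $n-d^2$. At infinity the $h_j$ are holomorphic, so $\mathcal W=O(t^{\nu(J-1)})$.

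Thus $\mathcal W$ is a non-zero rational function. Counting its zeros and poles, we get
$$mn-(m+d)d^2\leqslant\nu(J-1)<dJ .$$
This contradicts the definition of $J$.
\end{proof}

\subsection{The primes outside $\Sigma$}
Let $p\notin\Sigma$ and $\pp\mid p$. The coefficient of $u^i$ in $\lambda_{ab}$, for $i\geqslant1$, is an element of $\OO_\pp$ divided by $i$. So every entry of $M_n$ has valuation at least $-\lfloor\log n/\log p\rfloor$. An entry can be non-integral only if it lies in one of the $m(n-p)_+$ rows which are not low, and in one of the $(d-2)J$ columns with $j\geqslant3$.

The low rows of $M_n$ have rank at most $\rho_n(p)+(mn-dJ)$ modulo $\pp$. By row operations over $\OO_\pp$ among these rows, we can make at least $e_n(p)-O(1)$ of them divisible by $\pp$. They all remain integral. Expanding the determinant, we obtain
\begin{equation}\label{local}
v_\pp(\Delta_n)\geqslant e_n(p)-O(1)-\min\big((d-2)J,\ m(n-p)_+\big)\Big\lfloor\frac{\log n}{\log p}\Big\rfloor ,
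\end{equation}
uniformly in $p$. For $p>n$ we also have $v_\pp(\Delta_n)\geqslant0$.

\subsection{The inequality for small configurations}

\begin{proof}[Proof of Theorem \ref{ineq}]
Here $d=m$ and $J=n-O(1)$. We estimate $\Delta_n$ at each place and apply the product formula. The number $(mn)!$ of terms in the determinant is $\exp(o(n^2))$.

\smallskip\noindent
\emph{First step: the primes outside $\Sigma$.}
We sum \eqref{local} over the primes $p\leqslant mn$ outside $\Sigma$. In the last term, the primes $p\leqslant\sqrt n$ contribute $o(n^2)$. For the others we use the prime number theorem and
$$\int_0^1\min\big(m-2,\ m(1-z)\big)\,dz=\frac{m^2-4}{2m} .$$
The primes $p>mn$ contribute non-negatively. Hence
\begin{equation}\label{good}
\sum_{p\notin\Sigma}\ \sum_{\pp\mid p}v_\pp(\Delta_n)\frac{\log N\pp}{[K:\Q]}\ \geqslant
\sum_{p\notin\Sigma,\ p\leqslant mn}e_n(p)\log p-\frac{m^2-4}{2m}\,n^2-o(n^2).
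\end{equation}

\smallskip\noindent
\emph{Second step: the primes above $\Sigma$.}
Let $\pp$ lie above $\Sigma$, and suppose first that all non-zero $\ell_b(a)$ are units at $\pp$. Then all entries have valuation at least $-O(\log n)$, and so $v_\pp(\Delta_n)\geqslant-O(n\log n)$.

The remaining case is $\pp=\qq$ with $k\geqslant2$. Choose $b_0\in B_0$. The forms $\ell=\ell_{b_0}$ and $\ell'=\det(b_0^*,\cdot\,)$ are a basis of the linear forms over $\OO_K$. We may therefore use the basis $\ell^e\ell'^{\,J-1-e}$, $0\leqslant e<J$, of $\mathcal F$. This changes $\Delta_n$ only by a unit.

Let $\varpi$ be a uniformizer at $\qq$, let $a\in B_0$, and substitute $u=\varpi z$. Then $\ell(a+ua^*)$ becomes divisible by $\varpi$. The first $n$ coefficients of each $\lambda_{ab}(\varpi z)$ have valuation at least $-O(\log n)$. So the entry in row $(a,i)$ and in a column of exponent $e$ has valuation at least
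$$e-i-O(\log n).$$
This also holds for the appended columns if we give them the exponent $0$. In the rows with $a\notin B_0$, all valuations are at least $-O(\log n)$.

A term of the determinant matches the $kn$ rows belonging to $B_0$ with $kn$ distinct columns. Apart from the appended columns, each exponent occurs $m$ times. So the exponents of these $kn$ columns add up to at least $(kn)^2/(2m)-O(n)$. The indices $i$ of the rows add up to at most $kn^2/2$. Therefore
\begin{equation}\label{bad}
v_\qq(\Delta_n)\geqslant-\frac{k(m-k)}{2m}\,n^2-O(n\log n).
\end{equation}

\smallskip\noindent
\emph{Third step: the infinite places.}
Fix an embedding $K\to\C$ and a metric as in the hypothesis. After rescaling it, we can write $\|w\|^2=|\xi(w)|^2+|\eta(w)|^2$, where $(\xi,\eta)$ is obtained from $(x,y)$ by an element of $SL_2(\C)$. Passing to the basis $P_e=\xi^e\eta^{J-1-e}$ of $\mathcal F\otimes\C$ does not change $\Delta_n$. By the binomial theorem,
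\begin{equation}\label{FS}
|P_e(w)|\leqslant\binom{J-1}{e}^{-1/2}\|w\|^{J-1}.
\end{equation}

For $a\in B$, let $a^\perp=a^*+\beta a$ be orthogonal to $a$. Since $\det(a,a^\perp)=1$, we have $\|a^\perp\|=1/\|a\|$. To the block of rows belonging to $a$ we apply the transformation
$$F(u)\longmapsto(1+\beta u)^{J-1}F\Big(\frac u{1+\beta u}\Big)$$
of $\C[u]/u^n$. Its matrix is triangular with ones on the diagonal, so $\Delta_n$ is unchanged. Its entries have size at most $e^{O(n)}$, so the appended columns now have entries of size at most $e^{O(n)}$. On the other columns, the effect is to replace $a^*$ by $a^\perp$, both in $P_e(a+ua^*)$ and in $E_{j,a}$. For $E_{j,a}$ this uses $\sum_bc_b^{(j)}\ell_b(a)=0$.

The angle between $a$ and $a+ua^\perp$ has tangent $|u|/\|a\|^2$. So the new functions $E_{j,a}$ are holomorphic for $|u|<\|a\|^2\tan\theta$. Fix $0<R<\tan\theta$. On the circle $|u|=R\|a\|^2$ they are bounded independently of $n$, and $\|a+ua^\perp\|^2=\|a\|^2(1+R^2)$. By \eqref{FS} and Cauchy's inequality, the entry in row $(a,i)$ and in a column of exponent $e$ is
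$$O\Big(\binom{J-1}{e}^{-1/2}\cdot\|a\|^{J-1-2i}\,(1+R^2)^{(J-1)/2}\,R^{-i}\Big).$$

This bound is the product of a column factor and a row factor. For a given $a$, the exponents $J-1-2i$ add up to $O(n)$. So the product of all row factors is
$$\Big(\frac{1+R^2}R\Big)^{mn^2/2}e^{O(n)} .$$
By Stirling's formula, $\sum_e\log\binom{J-1}e=\frac12n^2+O(n\log n)$. So the product of all column factors is $\exp\big(-\frac m4n^2+o(n^2)\big)$. The $O(1)$ appended columns contribute a further factor $e^{O(n)}$. We now let $R$ tend to $\tan\theta$, so that $(1+R^2)/R$ tends to $2/\sin2\theta$. We obtain
\begin{equation}\label{arch}
\log|\Delta_n|\leqslant\Big(\frac m2\log\frac2{\sin2\theta}-\frac m4+o(1)\Big)n^2 .
\end{equation}

\smallskip\noindent
\emph{Conclusion.}
Since $\Delta_n\neq0$, the sum of $v_\pp(\Delta_n)\log N\pp/[K:\Q]$ over all $\pp$ equals the average of $\log|\Delta_n|$ over the embeddings of $K$. The theorem follows from \eqref{good}, \eqref{bad} and \eqref{arch}.
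\end{proof}

\subsection{The inequality for large configurations}

\begin{proof}[Proof of Proposition \ref{large}]
The exceptional primes do not depend on the vectors $a^*$, so we take $a^*=(-1,0)$ for all $a$. Then $\lambda_{ab}=\log(1\pm u/\ell_b(a))$, with $1\leqslant|\ell_b(a)|\leqslant H$. Put $L=mn$, so that $J\leqslant L/d\leqslant L/3$.

Multiply the row $(a,i)$ of $M_n$ by $\lcm(1,\dots,n)\prod_{b\neq a}\ell_b(a)^i$. This factor has absolute value at most $e^{n+o(n)}H^{dn}$, and it makes the row integral. We obtain a non-zero integer determinant $D_n$. Cauchy's inequality on $|u|=\frac12$ bounds the entries of $M_n$ by $O\big((H+1)^J2^n\big)$. Hence
$$\log|D_n|\leqslant\big(\delta+o(1)\big)L^2,\qquad\text{where}\quad\delta=\frac{\log(H+1)}d+\frac{d\log H+2}m .$$

Let $p$ be exceptional with $n<p\leqslant L/3$. By Corollary \ref{split} and \eqref{local},
$$v_p(D_n)\geqslant L-p-J-O(1)\geqslant L/3-O(1).$$
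We estimate the primes $p\leqslant n$ trivially, and find
$$\sum_{p\leqslant L/3,\ p\text{ exceptional}}\log p\ \leqslant\Big(3\delta+\frac1m+o(1)\Big)L .$$
This holds for all large $n$. So the exceptional primes have upper density at most $9\delta+3/m$, which is at most an absolute constant times $(1/d+d/m)\log H$.
\end{proof}

\end{document}
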